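\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}

\begin{document}

\title[Knapp examples and $L^2$ restriction]{Knapp examples determine the range of $L^2$ Fourier restriction to every smooth submanifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be surface measure on a compact piece of a smooth submanifold of $\R^n$, of any dimension and with no assumption on curvature. Let $\alpha(\mu)$ be the supremum of those $\alpha$ for which $\mu(P)\le C|P|^\alpha$ for all ellipsoids $P$. We prove that
$$\|\hat f\|_{L^q(\mu)}\le C\|f\|_{L^p(\R^n)}\qquad\text{whenever}\qquad 2\le q<\alpha(\mu)\,p'.$$
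By Knapp's example the bound fails for $q>\alpha(\mu)p'$. Weighted measures, such as affine surface measure, are also allowed. Apart from the endpoint, this settles in all dimensions and codimensions the problem solved by Ikromov and M\"uller for surfaces in $\R^3$. The proof uses polynomial partitioning in phase space to reduce matters to semialgebraic test functions, which are then decomposed by means of tangent hyperplanes.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q=[-1,1]^d$, let $\Gamma:Q\to\R^n$ be a smooth map, and let $w\ge0$ be a weight. We ask for which $p$ and $q$ one has
\begin{equation}\label{eq:res}
\Big(\int_Q\big|\hat f(\Gamma(u))\big|^q\,w(u)\,du\Big)^{1/q}\le C\|f\|_{L^p(\R^n)}
\end{equation}
for all Schwartz functions $f$. Our weights have the form $w=|h|^r$, where $h\not\equiv0$ is a smooth real function and $r>0$. This includes smooth densities, surface measure, affine arclength and affine surface measure. We write $\mu$ for the image of $w\,du$ under $\Gamma$.

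Knapp's example gives a necessary condition. If $\hat f$ is a bump function on an ellipsoid $P$, then \eqref{eq:res} gives $\mu(P)\le C|P|^{q/p'}$. Inequalities of this kind were proposed by Oberlin \cite{Ob} as an affine invariant measure of curvature, and were studied in all codimensions by Gressman \cite{Gr}. Put
$$\alpha(\mu)=\sup\big\{\alpha\ge0:\ \mu(P)\le C_\alpha|P|^\alpha\text{ for all ellipsoids }P\subset\R^n\big\}\in[0,1].$$
Then \eqref{eq:res} forces $q\le\alpha(\mu)p'$.

For $q=2$ and hypersurfaces with nonvanishing curvature, this condition is sufficient by the theorem of Stein and Tomas \cite{To}. Their argument converts decay of $\hat\mu$ into a restriction bound (Greenleaf \cite{Gl}). The outcome is sharp for convex hypersurfaces of finite type (Iosevich \cite{Io}), but not for general hypersurfaces, and typically not in higher codimension. For hypersurfaces in $\R^3$ the sharp range was found by Ikromov and M\"uller \cite{IM}, with the endpoint, for a class of finite type surfaces containing all analytic ones. Their analysis uses Newton polyhedra in adapted coordinates and is specific to two variables. In higher codimension, sharp results are known for classes of quadratic or homogeneous manifolds; see Christ \cite{Ch}, Mockenhaupt \cite{Mo}, De Carli and Iosevich \cite{DI}, and the discussion in \cite{CLMP}.

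A second line of work allows arbitrary smooth $\Gamma$, which may oscillate infinitely often, and takes for $w$ the affine weight. Sj\"olin \cite{Sj} treated plane curves. Building on Drury \cite{Dr}, Chen, Fan and Wang \cite{CFW} treated the curves $(t,\dots,t^{n-1},\phi(t))$, and Jesurum \cite{Je} all smooth curves. Li \cite{Li} proved the $L^2$ estimate for all smooth surfaces in $\R^3$. The recently announced solutions of the restriction conjecture \cite{OA,Chu} go beyond $L^2$, but concern positively curved hypersurfaces.

We show that for $q\ge2$ Knapp's example is always the only obstruction.

\begin{thm}\label{thm:main}
Let $d,n\ge1$, and let $\Gamma$ and $w$ be as above. Let $1<p<\infty$ and $2\le q<\infty$. Then \eqref{eq:res} holds if $q<\alpha(\mu)p'$, and fails if $q>\alpha(\mu)p'$.
\end{thm}

Neither limitation in this statement can be dropped. On the line $q=\alpha(\mu)p'$ the bound holds for the sphere, but fails for the oscillating curves of \cite[Proposition 1]{CFW}. We do not determine when it holds there. For each $q<2$ the theorem is false for spheres of large dimension, since then $\alpha(\mu)=\frac{n-1}{n+1}$ while \eqref{eq:res} also requires $p'>\frac{2n}{n-1}$.

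Theorem \ref{thm:main} reduces the restriction problem to measuring the sets $\Gamma^{-1}(P)$. As an example, we get the affine Stein--Tomas theorem off the scaling line, which for $n=3$ is contained in \cite{Li}.

\begin{pro}\label{pro:affine}
Let $n\ge2$, let $\phi$ be smooth on $[-1,1]^{n-1}$, and take $\Gamma(u)=(u,\phi(u))$ and $w=|\det\nabla^2\phi|^{1/(n+1)}$. Then \eqref{eq:res} holds for $2\le q<\frac{n-1}{n+1}p'$.
\end{pro}

We deduce Theorem \ref{thm:main} from two lemmas, whose statements need some language. From now on $Q$ is the cube $[-1,1]^m$ in the dimension at hand, and $R$ is a large parameter. The bounds implicit in $O(\cdot)$ and $\lesssim$ do not depend on $R$. A set or function is \emph{tame} if it is semialgebraic of complexity $O(1)$. A real polynomial of degree $O(1)$ is \emph{bounded} if its coefficients are $O(1)$, and \emph{moderate} if they are at most $R^{O(1)}$ in size. A function $\psi$ is \emph{$\theta$-smooth} if $|\partial^j\psi|\lesssim_j\theta^{-|j|}$ for all multi-indices $j$.

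A \emph{box} is a bijection $\chi$ of $\R^m$ such that $\chi$ and $\chi^{-1}$ are moderate polynomial maps. Its Jacobian is constant. We use the same word for the set $X=\chi(Q)$. A \emph{chirp} on $X$ is a function $e^{ia}\cdot(\psi\circ\chi^{-1})$, where $a$ is a moderate polynomial and $\psi$ is $1$-smooth and supported in $Q$. Constants in estimates for chirps may depend on the degrees and the other bounds in these definitions.

The first lemma says that an oscillatory integral operator can be tested on chirps.

\begin{lem}\label{lem:test}
Let $1\le p_1,p_2\le2$, and let $\Psi$ be a moderate polynomial on $\R^{n_1}\times\R^{n_2}$ with $|\nabla\Psi|\lesssim R$ on $Q$. Put $\Lambda(f,g)=\iint e^{i\Psi(x,y)}f(x)g(y)\,dx\,dy$. Suppose that $B\ge R^{-O(1)}$ and
\begin{equation}\label{eq:test}
|\Lambda(f,g)|\lesssim B\,|X|^{1/p_1}|Y|^{1/p_2}
\end{equation}
for all chirps $f,g$ on boxes $X,Y\subset Q$. Then, for every $\eps>0$ and all $f,g$ supported in $\frac14Q$,
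$$|\Lambda(f,g)|\lesssim R^\eps B\,\|f\|_{p_1}\|g\|_{p_2}.$$
\end{lem}

Boxes are curved in general, so chirps are much more varied than Knapp examples. The second lemma says that for the restriction problem they are no worse.

\begin{lem}\label{lem:chirp}
Let $1<p<2$, let $\Gamma$ be a bounded polynomial map, and let $U\subset Q$ be tame. Suppose that $\mu=\Gamma_*(1_U\,du)$ has a density bounded by $R^{O(1)}$, and that $\mu(P)\le K^2|P|^{2/p'}$ for all ellipsoids $P$, where $K\ge R^{-O(1)}$. Then, for every $\eps>0$ and every chirp $f$ on a box $X$,
$$\|\hat f\|_{L^2(\mu)}\lesssim R^\eps K|X|^{1/p}.$$
\end{lem}

Lemma \ref{lem:test} is proved by induction on the frequency. The pairs of phase space tiles that interact lie near an isotropic set. We cut its symplectic quotient by the polynomial partitioning of Guth and Katz \cite{GK}, which Guth \cite{Gu} brought into restriction theory. The tiles over one point of space fill at most half of the dimensions of the quotient, and for this reason the cut costs essentially nothing. Each piece then has lower frequency in suitable curved coordinates. Cutting phase space into curved boxes is in the spirit of Fefferman and Phong \cite{Fe}. Semialgebraic geometry is used for related purposes in \cite{KR,BGZZ}.

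Lemma \ref{lem:chirp} is proved by induction on the volume of an ellipsoid containing the frequencies. If no long direction of $X$ is normal to the manifold, a $TT^*$ argument finishes the proof. Otherwise we sort the interactions according to such a normal direction. A rank inequality, related to the classical theory of Gauss maps and dual varieties \cite{GH}, shows that this too costs essentially nothing.

Section \ref{sec:tools} fixes conventions and states some geometric tools, whose proofs are left to Section \ref{sec:app}. Sections \ref{sec:test} and \ref{sec:chirp} contain the proofs of the two lemmas. In Section \ref{sec:main} we obtain a local version of Theorem \ref{thm:main} and then the theorem itself. Proposition \ref{pro:affine} is proved in Section \ref{sec:affine}.

\section{Conventions and tools}\label{sec:tools}

Implicit constants may depend on every parameter other than $R$, including degrees and complexities. In contrast, \emph{the letter $C$ in an exponent depends only on the dimensions}. The distinction matters because degrees grow during our inductions. The number of steps in each induction is bounded independently of $R$ and of the degrees produced along the way.

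A quantity is \emph{negligible} if it is $O(R^{-A})$, where $A$ can be prescribed arbitrarily. Objects that we construct may depend on $A$. In this section $\eta>0$ is arbitrary. We often use the fact that, for a polynomial of degree $O(1)$, all derivatives on $2Q$ are controlled by the supremum on $Q$. A box is \emph{triangular} if $\chi_i(t)=\ell_it_i+b_i(t_1,\dots,t_{i-1})$ with constants $\ell_i$. Compositions of triangular boxes are triangular.

We rely on the following known facts.

\begin{enumerate}[(F1)]
\item Tameness is preserved by Boolean operations and projections, and points can be selected tamely from a tame family of sets. The members of such a family have $O(1)$ connected components, which can be labelled tamely. Two points of a component are joined in it by a tame arc. The variation of a continuous tame function along a tame arc is $O(1)$ times its oscillation. See \cite{BCR}.
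\item A tame subset of $Q$ of dimension at most $k$ is covered by $O(\theta^{-k})$ balls of radius $\theta\le1$, and so has $k$-dimensional area $O(1)$. See \cite{YC}.
\item (Yomdin--Gromov \cite{Gro,Bu}.) For each $j$, such a set is covered by the images of $O(1)$ maps of $(0,1)^k$ into it with $C^j$ norm at most $1$. Taking Taylor polynomials on small cubes gives $O(R^\eta)$ bounded polynomial maps of the $k$-cube, whose images have a union at negligible Hausdorff distance from the set. We call these maps \emph{charts}.
\item A tame set is a union of $O(1)$ tame pieces, in each of which any two points $x,y$ are joined by an arc of length $O(|x-y|)$. See \cite{KP}.
\item Given a finitely supported measure on $\R^m$ and $D_0\ge1$, there is a nonzero polynomial of degree at most $D_0$ such that each component of the complement of its zero set carries a proportion $O(D_0^{-m})$ of the mass \cite{GK}. For any polynomial of degree $O(D_0)$, a tame set of dimension at most $k$ meets $O(D_0^k)$ such components \cite[Theorem A.2]{ST}. These constants do not depend on $D_0$.
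\end{enumerate}

\begin{lem}\label{lem:box}
Let $O(1)$ tame functions on $Q$ be given, of size at most $R^{O(1)}$. There are $O(R^\eta)$ triangular boxes $\chi_j$ with $\chi_j(Q)\subset Q$, and $1$-smooth functions $\varphi_j$ supported in $\frac14Q$, such that
\begin{enumerate}[(a)]
\item $1_Q-\sum_j\varphi_j\circ\chi_j^{-1}$ is negligible in $L^1$;
\item each given function, composed with $\chi_j$, differs on $Q$ from a moderate polynomial by a negligible amount.
\end{enumerate}
\end{lem}

By including an indicator function, we can make each box lie inside or outside a given tame set. By scaling, the ambient cube may have any size $R^{O(1)}$.

\begin{lem}\label{lem:gen}
Suppose that to every box $\chi$ is assigned a partition of $Q$ into $O(1)$ tame sets. Call $t$ \emph{generic} for $\chi$ if the ball $B(t,R^{-\eta})$ lies in one of these sets. Then every box $\chi_0$ contains $O(R^\eta)$ boxes $\chi_0\circ\chi_j$, with $\chi_j$ triangular, such that the images of their generic points cover $\chi_0(Q)$ up to a set of negligible measure.
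\end{lem}

\begin{lem}\label{lem:stat}
Let $\phi(y,t)$ be a moderate polynomial in two groups of variables, of which the first may be empty, and let $1\le L\le R^{O(1)}$. There are $O(R^\eta)$ triangular boxes $\Theta_j$ in $Q$, and $1$-smooth $\varphi_j$ supported in $\frac14Q$, such that $|\nabla_t(\phi\circ\Theta_j)|\le R^\eta L$ on $Q$, and
$$\int\Big|\int e^{i\phi}\,\psi\cdot\Big(1-\sum_j\varphi_j\circ\Theta_j^{-1}\Big)\,dt\Big|\,dy$$
is negligible for every $L^{-1}$-smooth $\psi$ supported in $Q$.
\end{lem}

\begin{lem}\label{lem:rank}
Let $F$ be a tame $C^1$ map on a tame open set of diameter $O(1)$. If the $(k+1)$-st singular value of $dF$ is everywhere at most $\theta$, then the image of $F$ lies within $O(\theta)$ of a tame subset of itself of dimension at most $k$.
\end{lem}

\section{Proof of Lemma \ref{lem:test}}\label{sec:test}

We write points of the product of the two phase spaces as $(x,\xi,y,\zeta)$. For a map $\Phi$ into this product, let $\omega_1$ and $\omega_2$ be the pullbacks of $\sum d\xi_i\wedge dx_i$ and $\sum d\zeta_i\wedge dy_i$. We first cut a nearly isotropic set into pieces on which both forms are small.

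\begin{lem}\label{lem:cut}
For $m,k\ge0$ and $0<\eps<1$ there is $\vartheta\in(0,1]$, depending only on these and on the dimensions, with the following property. Let $\beta$ be a fixed negative power of $R$. Let $\Phi$ be a bounded polynomial map of the $m$-cube with
$$|\omega_1+\omega_2|+|\omega_1^{k+1}|\lesssim\beta,$$
and let $\nu$ be a probability measure on finitely many points within $O(\beta)$ of its image. Then there are $\rho\in[\beta,\beta^\vartheta]$, $N\ge1$, and disjoint sets $\W_\iota$ of these points such that:
\begin{enumerate}[(a)]
\item $\sum_\iota\nu(\W_\iota)\gtrsim\rho^\eps$, and $\nu(\W_\iota)\lesssim\rho^{-\eps}N^{-2}$ for each $\iota$;
\item a ball of radius $\beta$ in $(x,\xi)$-space or $(y,\zeta)$-space meets the projections of $O(\rho^{-\eps})$ of the $\W_\iota$, and a ball of radius $\beta$ in $x$-space or $y$-space meets the projections of $O(\rho^{-\eps}N)$ of them;
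\item each $\W_\iota$ is within $O(\rho)$ of the image of a cube under a bounded polynomial map with $|\omega_1|+|\omega_2|\lesssim\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
We induct on $m+k$. If $m=0$ or $k=0$, take $\rho=\beta$, $N=1$ and a single set. Otherwise let $\vartheta'$ work for $(m-1,k)$ and $(m,k-1)$, with $\eps/2$ in place of $\eps$. For a large dimensional constant $C_1$ put
$$\rho_0=\beta^{\eps\vartheta'/C_1},\qquad\kappa=\rho_0^{\eps/C_1},$$
and define $\vartheta$ by $\beta^\vartheta=\kappa^{\vartheta'}$. We use (F3) with $\eta$ so small that $R^\eta\le\beta^{-\eps\vartheta/4}$. Attach to each point a parameter $s$ such that $\Phi(s)$ is within $O(\beta)$ of it.

Suppose that half of the mass has $|\omega_1^k(s)|\le\kappa$. Cover this set of parameters by charts, keep one that accounts for mass $\gtrsim R^{-\eta}$, and apply the case $(m,k-1)$ with $\kappa$ in place of $\beta$. This gives the conclusion. So we may assume that half of the mass has $|\omega_1^k(s)|>\kappa$.

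\emph{A normal form.} Keeping mass $\gtrsim\kappa^C$, we localize to a ball, whose radius is a large dimensional power of $\kappa$, about a parameter where $|\omega_1^k|>\kappa$. Translate this parameter to $0$. Split the coordinates as $s=(s',s'')$, $s'\in\R^{2k}$, so that the Pfaffian of $\omega_1$ in the $s'$ directions has size $\gtrsim\kappa$.

Let $Z_i$ be the vector field that equals $\partial/\partial s_i''$ modulo the $s'$ directions and is $\omega_1$-orthogonal to them. Evaluating $\omega_1^{k+1}$ on $Z_i$, $Z_j$ and the $s'$ directions gives $\omega_1(Z_i,Z_j)=O(\kappa^{-C}\beta)$. So $\omega_1(Z_i,\cdot)=O(\kappa^{-C}\beta)$. Let $F(s',s'')$ be the point reached from $(s',0)$ after unit time along $\sum_is_i''Z_i$, with the coefficients $s_i''$ frozen. On a complex ball of radius $\kappa^C$, the map $F$ is holomorphic and invertible with bounds $\kappa^{-C}$, and the contraction of $F^*\omega_1$ with the Euler field in $s''$ is $O(\kappa^{-C}\beta|s''|)$. Since $\omega_1$ is closed, the homotopy formula shows that $F^*\omega_1$ differs from its restriction to $s''=0$ by $O(\kappa^{-C}\beta)$.

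Rescale a smaller cube of side $\kappa^C$ to $Q$, and replace $\Phi\circ F$ by a Taylor polynomial of high degree. We may thus assume that $\Phi$ is a bounded polynomial map, that the remaining parameters lie in $\frac12Q$, and that
\begin{equation}\label{eq:normal}
\omega_1=\omega_0+O(\beta^{9/10}),\qquad\omega_2=-\omega_0+O(\beta^{9/10}),
\end{equation}
where $\omega_0$ is a $2$-form in $s'$ alone whose inverse is $O(\kappa^{-C})$.

\emph{Fibres.} By \eqref{eq:normal}, along any arc we have
$$|\dot s'|\lesssim\kappa^{-C}\big(|\dot x|+|\dot\xi|+\beta^{9/10}|\dot s|\big).$$
By (F1), if $(x,\xi)$ is confined to a ball of radius $O(\beta)$, then $s'$ is confined to $O(1)$ balls of radius $\beta^{1/2}$.

Next confine only $x$ to such a ball, and cover the resulting set of parameters by charts. On each chart $dx=O(\beta)$, so the pullback of $\omega_0$ is $O(\beta^{9/10})$. The restriction of $\omega_0$ to any subspace of dimension $k+1$ has norm $\gtrsim\kappa^C$. Hence the $(k+1)$-st singular value of $ds'$ on the chart is at most $\beta^{1/3}$. By Lemma \ref{lem:rank}, $s'$ lies within $O(\beta^{1/3})$ of one of $O(R^\eta)$ tame sets of dimension at most $k$. Both statements also hold for $(y,\zeta)$ and $y$.

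\emph{The partition.} Apply (F5) in $s'$-space with a large constant $D_0$, and multiply the polynomial by $O(D_0)$ linear factors that divide the cube into subcubes $D_0$ times smaller. Repeat this in each cell, for $J$ generations, where $J$ is least with $\rho:=D_0^{-J}\le\rho_0$. Put $N=\rho^{-k}$. If $D_0$ is large enough, each final cell has mass at most $\rho^{-\eps}N^{-2}$, and each of the tame sets above meets at most $\rho^{-\eps/2}N$ final cells. At most $\rho^{-C}$ zero sets have been used.

Suppose that half of the remaining mass has $s'$ within $\beta^{1/4}$ of these zero sets. Then mass $\gtrsim\rho^C$ lies within $O(\beta^{1/4})$ of the image under $\Phi$ of one chart of dimension $m-1$. Apply the case $(m-1,k)$ with $\beta^{1/4}$ in place of $\beta$. The loss $\rho^C\ge\beta^{\eps\vartheta'/8}$ is acceptable by the choice of $\rho_0$.

Otherwise let $\W_\iota$ consist of the points whose $s'$ lies in the final cell $\iota$ and is farther than $\beta^{1/4}$ from all the zero sets. Then (a) holds because $\kappa^C\ge\rho^\eps$. The ball of radius $\beta^{1/4}$ about such an $s'$ lies in its cell, so (b) follows from the description of the fibres. For (c), restrict $\Phi$ to a slice on which $s'$ is a fixed point of the cell.
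\end{proof}

The next lemma finds coordinates in which a nearly isotropic set has small frequencies. We write $d\chi^{-1}$ and $d\chi^{-T}$ for the inverse of the matrix $d\chi(t)$ and its transpose.

\begin{lem}\label{lem:straight}
Let $R^{-1}\le\rho\le R^{-\eta}$, and let $s\mapsto(x(s),\xi(s))\in\R^{2n}$ be a bounded polynomial map of a cube with $|\sum d\xi_i\wedge dx_i|\lesssim\rho$. Let $\nu$ be a measure on finitely many points $(x,\xi)$ with $x\in\frac12Q$, lying within $O(\rho)$ of its image. Then there are a box $\chi$ in $Q$ and a bounded polynomial $a$ such that
\begin{equation}\label{eq:thick}
|d\chi^{-1}|\lesssim R^{C\eta}\rho^{-1},\qquad|d\chi^{-T}\nabla a|\lesssim R^{C\eta}\qquad\text{on }Q,
\end{equation}
and a proportion $\gtrsim R^{-C\eta}$ of $\nu$ consists of points $(\chi(t),\xi)$ with $t\in\frac14Q$ and $|d\chi(t)^T\xi-\nabla a(t)|\lesssim\rho$.
\end{lem}

\begin{proof}
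By the Poincar\'e lemma there is a bounded polynomial $S$ with $\xi\cdot dx-dS=O(\rho)$. For $x'\in\frac34Q$ consider the set $\{s:|x(s)-x'|\le C_2\rho\}$, where $C_2=O(1)$ is large. By (F1), $S$ varies by $O(\rho)$ on each of its components. In each component select tamely points $s_0,\dots,s_n$ so that every value of $\xi$ on the component equals $\xi(s_0)+\sum_j\lambda_j(\xi(s_j)-\xi(s_0))$ with $|\lambda_j|\le1$. The vertices of a simplex of maximal volume in the affine span have this property.

Apply Lemma \ref{lem:box} on $\frac34Q$ to these selections and their domains. Fix one of the boxes $\chi$ and a label of a component over it. Up to negligible errors, the $s_j$ are bounded polynomials in $t$, and $x\circ s_j-\chi$ and $S\circ s_j-S\circ s_0$ are $O(\rho)$. So are their derivatives. With $a=S\circ s_0$ we get $d\chi^T\xi(s_j)-\nabla a=O(\rho)$ for each $j$. Therefore
\begin{equation}\label{eq:low}
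|d\chi(t)^T\xi(s)-\nabla a(t)|\lesssim\rho\quad\text{for all }s\text{ in the component over }\chi(t).
\end{equation}
This property passes to smaller boxes.

In each box apply Lemma \ref{lem:gen}, partitioning according to whether $|d\chi^{-1}|\le R^{3\eta}/\rho$. We obtain $O(R^{2\eta})$ boxes. Since $\chi^{-1}$ maps a box into $Q$, (F1) applied on coordinate lines shows that the part of a box where this inequality fails has relative measure $O(R^{-3\eta})$ in each ball of radius $\rho$. Let $v$ be a uniformly random vector with $|v|\le\rho$. It follows that, for each $x\in\frac12Q$, with probability at least $1/2$ the point $x+v$ is the image of a generic point at which the inequality holds.

Fix a $v$ for which this happens for half of the mass. By pigeonholing, fix the box, the label of the component that contains the parameter of the point, and a cube of side comparable to $R^{-\eta}$ on which the inequality holds and whose inner quarter contains the generic point. Rescale that cube to $Q$ and translate the box by $-v$. The first bound in \eqref{eq:thick} holds by construction. The other assertions follow from \eqref{eq:low}.
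\end{proof}

We now prove Lemma \ref{lem:test}. It is enough to obtain the bound with $R^{C\eps}$, for small $\eps$. Put $\delta=R^{-\eps}$ and $\beta=\delta^{1/3}$. Let $\vartheta$ be given by Lemma \ref{lem:cut} with $m=k=2(n_1+n_2)$, and take $\eta$ so small that every factor $R^{C\eta}$ below is at most $\beta^{-\eps\vartheta}$.

A \emph{tile} is a point $c=(x_c,\xi_c)$ of the $\delta$-lattice with $x_c\in\frac12Q$ and $\xi_c\in Q$. A function $f_c$ is \emph{adapted} to $c$ at frequency $\lambda$ if it is supported in $x_c+\delta Q$, and $e^{-i\lambda\xi_c\cdot x}f_c$ is $R^{O(1)}$ times a $(\delta\lambda)^{-1}$-smooth function. Fix a smooth $\varphi$ supported in $Q$ whose integer translates sum to $1$, and put
$$\Pi_c^\lambda f=\varphi\Big(\frac{x-x_c}\delta\Big)\,\varphi\Big(\frac{-i\nabla-\lambda\xi_c}{\delta\lambda}\Big)f.$$
This is adapted to $c$ if $\lambda\ge\delta^{-2}$ and $\|f\|_1\le R^{O(1)}$. Moreover
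\begin{equation}\label{eq:Pi}
|\Pi_c^\lambda f|\le|f|*k_\lambda,\qquad\sum_c\|\Pi^\lambda_cf\|_2^2\lesssim\|f\|_2^2,
\end{equation}
where $\|k_\lambda\|_1\lesssim1$ and $k_\lambda$ does not depend on $c$. For a family $(f_c)$ write
$$[f_c]_p=\Big\|\Big(\sum_c|f_c|^{p'}\Big)^{1/p'}\Big\|_p.$$

We claim that, for $\delta^{-3}\le\lambda\le R^2$, for every moderate $\Psi$ satisfying \eqref{eq:test}, and for all families $(f_c)$, $(g_e)$ adapted at frequency $\lambda$,
\begin{equation}\label{eq:claim1}
W:=\sum_{c,e}|\Lambda(f_c,g_e)|\lesssim\delta^{-C}\lambda^{C_0\eps}B\,[f_c]_{p_1}[g_e]_{p_2}+\text{negligible}.
\end{equation}
Here $C_0$ is a large dimensional constant. The claim implies the lemma. Indeed, normalize $f$ and $g$ and take $\lambda=R^2$. Since $|\nabla\Psi|\lesssim R$, we may replace $f$ and $g$ by $\sum\Pi_c^\lambda f$ and $\sum\Pi_e^\lambda g$ with negligible error. Also $[\Pi_c^\lambda f]_p\lesssim\|f\|_p$ for $1\le p\le2$, by \eqref{eq:Pi} and interpolation.

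If $\lambda\le\delta^{-4}$, expand $f_c$ and $g_e$ in Fourier series on $Q$ and multiply by a fixed cutoff. The terms are chirps on $Q$, and all but $\delta^{-C}$ of them have a negligible sum. So \eqref{eq:claim1} follows from \eqref{eq:test}. For $\lambda>\delta^{-4}$ we deduce the claim from the same claim at a frequency at most $\beta^{\vartheta/2}\lambda$. We may assume that $W\ge R^{-O(1)}$.

\emph{Step 1: the interacting tiles.} Apply Lemma \ref{lem:stat} to $\Psi$, with no variables in the first group and with $L=\lambda$. On one of the boxes $\Theta$ put $h=\lambda^{-1}\Psi\circ\Theta$, so that $|dh|\le R^\eta$. The corresponding part of $\Lambda(f_c,g_e)$ has phase $\lambda(h+(\xi_c,\zeta_e)\cdot\Theta)$, and its amplitude is $R^{O(1)}$ times a $(\delta\lambda)^{-1}$-smooth function. By integration by parts it is negligible, unless $(c,e)$ is within $O(\delta)$ of the image of the tame set
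$$\big\{(t,\xi,\zeta)\in Q:\ |dh(t)+(\xi,\zeta)\cdot d\Theta(t)|\le R^\eta\delta\big\}$$
under the map defined by $(x,y)=\Theta(t)$. On a chart of this set, the polynomial form $dh+\xi\cdot dx+\zeta\cdot dy$ is $O(R^\eta\delta)$. Differentiating gives $|\omega_1+\omega_2|\lesssim\beta$.

Give $(c,e)$ the weight $|\Lambda(f_c,g_e)|$. One chart accounts for weight $\gtrsim R^{-2\eta}W$, and we apply Lemma \ref{lem:cut} to it. Let $W_\iota$ be the weight of $\W_\iota$. Let $F_\iota$ and $G_\iota$ be the norms $[\,\cdot\,]_{p_1}$ and $[\,\cdot\,]_{p_2}$ of the subfamilies indexed by the tiles that occur in $\W_\iota$.

\emph{Step 2: one piece.} Put $\lambda'=R^\eta\rho\lambda$, so that $\delta^{-3}\le\lambda'\le\rho^{1/2}\lambda$. We show that
\begin{equation}\label{eq:piece}
W_\iota\lesssim R^{C\eta}\delta^{-C}(\lambda')^{C_0\eps}B\,F_\iota G_\iota+\text{negligible}.
\end{equation}
Apply Lemma \ref{lem:straight} on the $x$ side and then on the $y$ side, keeping a proportion $\gtrsim R^{-C\eta}$ of $W_\iota$. We describe the $x$ side; the other is the same. For the tiles that are kept, write $x_c=\chi(t_c)$ and
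$$\tilde f_c(t)=e^{-i\lambda a(t)}f_c(\chi(t)).$$
By \eqref{eq:thick}, this is supported within $O(R^{C\eta}\delta/\rho)\le\rho$ of $t_c$. On the support, the phase $\lambda(\xi_c\cdot\chi-a)$ has gradient $O(\rho\lambda)$, and its higher derivatives are $O(\lambda)=O((\rho\lambda)^2)$. So $\tilde f_c$ is $R^{O(1)}$ times a $(\rho\lambda)^{-1}$-smooth function. Hence $\tilde f_c$ is the sum of $\Pi_{c'}^{\lambda'}\tilde f_c$ over the tiles $c'=(t',\xi')$, with an error that is negligible in $L^1$.

Each new tile comes from few old ones. To see this, let
$$\Xi(t,\xi')=d\chi(t)^{-T}\big(\nabla a(t)+R^\eta\rho\,\xi'\big).$$
This is a polynomial, and by \eqref{eq:thick} it and its derivatives are $O(R^{C\eta})$. Up to a negligible error, the convolution that defines $\Pi_{c'}^{\lambda'}\tilde f_c$ extends over $|t-t'|\lesssim\delta$. In the variable $x=\chi(t)$, its phase has gradient $\lambda(\xi_c-\Xi(t,\xi'))$, and its amplitude is $R^{O(1)}$ times an $(R^{C\eta}\delta\lambda)^{-1}$-smooth function. For $j\ge2$ the derivatives of order $j$ of the phase are $O((R^{C\eta}\delta\lambda)^j)$. So it is negligible unless
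\begin{equation}\label{eq:parent}
|x_c-\chi(t')|+|\xi_c-\Xi(t',\xi')|\le R^{C\eta}\delta.
\end{equation}
Keep only the tiles $c$ in one coset of a coarser lattice. At the cost of a further factor $R^{C\eta}$, each $c'$ then satisfies \eqref{eq:parent} for at most one $c$. Put $f'_{c'}=\Pi_{c'}^{\lambda'}\tilde f_c$ for that $c$, and $f'_{c'}=0$ if there is none.

By \eqref{eq:Pi}, the linear map $(\tilde f_c)\mapsto(f'_{c'})$ is bounded on $L^1(\ell^\infty)$ and on $L^2(\ell^2)$. By interpolation, $[f'_{c'}]_{p_1}\lesssim J_1^{-1/p_1}F_\iota$, where $J_1$ is the Jacobian of $\chi$. Likewise $[g'_{e'}]_{p_2}\lesssim J_2^{-1/p_2}G_\iota$. Index the boxes and polynomials of the two sides by $1$ and $2$, and let $\Lambda'$ be the form with phase
$$\Psi(\chi_1(t_1),\chi_2(t_2))+\lambda a_1(t_1)+\lambda a_2(t_2).$$
It satisfies \eqref{eq:test} with constant $BJ_1^{1/p_1-1}J_2^{1/p_2-1}$, because these substitutions take chirps to chirps. The weight that we kept is at most $J_1J_2\sum|\Lambda'(f'_{c'},g'_{e'})|$, up to a negligible error. So \eqref{eq:claim1} at frequency $\lambda'$ gives \eqref{eq:piece}.

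\emph{Step 3: summation.} By Lemma \ref{lem:cut}(b), each tile occurs for $O(\rho^{-\eps})$ values of $\iota$, and at each $x$ only $O(\rho^{-\eps}N)$ of the subfamilies are nonzero. H\"older's inequality at each point gives
$$\|F_\iota\|_{\ell^{p_1}}\lesssim\rho^{-\eps}N^{2/p_1-1}[f_c]_{p_1},\qquad\|G_\iota\|_{\ell^{p_2}}\lesssim\rho^{-\eps}N^{2/p_2-1}[g_e]_{p_2}.$$
Let $1/p_3=1/p_1+1/p_2\ge1$. By Lemma \ref{lem:cut}(a),
$$\|W_\iota\|_{\ell^{p_3}}\ge\Big(\sum W_\iota\Big)^{1/p_3}\big(\max W_\iota\big)^{1-1/p_3}\gtrsim\rho^{C\eps}N^{2/p_3-2}W.$$
Compare this with \eqref{eq:piece}, using H\"older's inequality once more. The powers of $N$ cancel, and we get \eqref{eq:claim1} with $\rho^{-C\eps}(\lambda')^{C_0\eps}$ in place of $\lambda^{C_0\eps}$. Since $\lambda'\le\rho^{1/2}\lambda$, this closes the induction if $C_0\ge2C$. Lemma \ref{lem:test} is proved.

\section{Proof of Lemma \ref{lem:chirp}}\label{sec:chirp}

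Let $\eps>0$ be small, and let $M$ be a large dimensional multiple of $1/\eps$. Put
$$\tau_j=R^{-\eta M^j},\qquad b=4n+1,\qquad\delta=\tau_{nb+1},$$
where $\eta$ is so small that $\delta\ge R^{-\eps}$.

We need amplitudes that depend on the frequency. A \emph{triple} consists of a box $X=\chi(Q)$, a moderate polynomial $a$, and a measurable function $\psi(t,u)$ that is $\delta$-smooth in $t$ and supported in $t\in Q$, uniformly in $u$. It defines
$$\T(u)=\int e^{i(a(x)+x\cdot\Gamma(u))}\,\psi(\chi^{-1}(x),u)\,dx.$$
Let $P$ be an ellipsoid with semi-axes between $R^{-O(1)}$ and $R^{O(1)}$, and let $U_P=U\cap\Gamma^{-1}(P)$. We will prove that
\begin{equation}\label{eq:claim2}
\|\T\|_{L^2(U_P)}\lesssim B(P)\,K|X|^{1/p},\qquad B(P)=\delta^{-C}\max(1,R^{\ell}|P|)^\eps,
\end{equation}
where $\ell$ depends only on $p$ and the exponents in the hypotheses of the lemma. Taking for $P$ a ball that contains $\Gamma(Q)$ gives the lemma.

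By the density bound, H\"older's inequality and the Hausdorff--Young inequality,
$$\|\hat g\|_{L^2(P,\mu)}\le R^{O(1)}|P|^{1/2-1/p'}\|g\|_p.$$
Choose $\ell$ so that this is at most $K\|g\|_p$ when $|P|\le R^{1-\ell}$. Expanding $\psi(\cdot,u)$ in a Fourier series costs a factor $\delta^{-C}$, so \eqref{eq:claim2} holds for such $P$. For larger $P$ we deduce \eqref{eq:claim2} from the same bound for ellipsoids of volume at most $R^{-\eta}|P|$.

An affine change of the frequency variable can be compensated by a linear change of $x$ and a linear term in $a$. Under such a change, $\T$ and $K|X|^{1/p}$ are multiplied by the same factor. So we may work in coordinates in which $P$ is the unit ball, keeping the value of $B(P)$. In these coordinates put
$$D(t)=\delta^{-1}d\chi(t)^{-1},\qquad\xi(t)=-(\nabla a)(\chi(t)).$$
Both are polynomials. We call the triple \emph{reduced} for $P$ if $|D|\le R^\eta$ and $|\xi|\le R^{4\eta}$ on $Q$.

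\begin{lem}\label{lem:reduce}
Let $P$ be the unit ball. Suppose that the integrand of $\T$ vanishes outside a tame set $S\subset X$, and let $H=\sup_y\delta^n|S\cap B(y,1/\delta)|$. Then on $U_P$, up to a negligible error, $\T$ is a sum of $O(R^\eta)$ terms $h_j\T_j$. Here the $\T_j$ come from reduced triples, and the constants $h_j>0$ satisfy
$$h_j\lesssim H,\qquad h_j|X_j|\lesssim|S|.$$
In particular $h_j|X_j|^{1/p}\lesssim|S|^{1/p}H^{1/p'}$.
\end{lem}

\begin{proof}
We use the lemmas of Section \ref{sec:tools} with an exponent $\eta'$ much smaller than $\eta$. Let $\varphi$ be a bump of integral $1$ on the unit ball, and write
$$\T(u)=\int e^{iy\cdot\Gamma(u)}\int e^{ia(x)}\Big[\psi(\chi^{-1}(x),u)\,\varphi(\delta(y-x))\,e^{i(x-y)\cdot\Gamma(u)}\Big]\delta^n\,dx\,dy.$$
Decompose the set $\{(y,x):x\in S,\ |y-x|\le1/\delta\}$ by Lemma \ref{lem:box}. In the coordinates of each box, $\chi^{-1}(x)$ and $\delta(y-x)$ are bounded polynomials, so the bracket is $\delta$-smooth. Now apply Lemma \ref{lem:stat} to the phase $a(x)$, with $L=1/\delta$.

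Each resulting box lies over a box $X_j$ in $y$-space. On it, $a(x)$ is a polynomial $a_j(y)$ plus a polynomial of size $O(R^{\eta'}/\delta)$. Integrating in $x$ therefore gives $h_je^{ia_j(y)}$ times an $R^{-\eta'}\delta$-smooth amplitude, where $h_j$ is $\delta^n$ times the constant volume of the fibres. Since the box lies in the set above,
\begin{equation}\label{eq:height}
h_j\le\delta^n|S\cap B(y,1/\delta)|\qquad\text{for all }y\in X_j.
\end{equation}
This gives both bounds on $h_j$, and it passes to smaller boxes.

Subdivide $X_j$ so that the amplitude becomes $\delta$-smooth. By Lemma \ref{lem:box}, subdivide further so that on each box either $|\nabla a_j|\le R^{4\eta}$, or $L_1\le|\nabla a_j|\le R^\eta L_1$ for some $L_1\ge R^{4\eta}$. Suppose that $|D_j|\le R^\eta$ on $Q$. In the first case the triple is reduced. In the second it is negligible by integration by parts in $y$, since the amplitude is $R^{-\eta}$-smooth in $y$ and the derivatives of $\nabla a_j$ are $O(L_1)$.

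Suppose instead that $\sup|D_j|>R^\eta$. Then one entry of $D_j$ has size $\gtrsim R^\eta$ on a tame subset $X_j'$ with $|X_j'|\gtrsim|X_j|$. By (F1), lines in the corresponding coordinate direction meet $X_j'$ in length $O(R^{-\eta}/\delta)$. Integrating \eqref{eq:height} over $X_j'$ gives $h_j|X_j|\lesssim R^{-\eta}|S|$. We repeat the whole construction on these terms, with $S=X_j$. After $O(1)$ rounds what is left is negligible, because $|\T_j|\lesssim|X_j|$. The number of rounds does not depend on $\eta'$ once $\eta'$ is small, so we can keep the number of terms $O(R^\eta)$.
\end{proof}

By Lemma \ref{lem:reduce} it suffices to prove \eqref{eq:claim2} for reduced triples, and we carry out the induction for these. Fix a reduced triple, with $P$ the unit ball.

\emph{Step 1: the incidence set.} Using a smooth partition of unity in $t$, write $\T=\sum_c\T_c$, where $c$ runs over cubes of side comparable to $\delta$. Let $\mathcal S$ be the tame set of $(u,t)\in U_P\times2Q$ such that
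\begin{equation}\label{eq:S}
|e\cdot(\Gamma(u)-\xi(t))|\le R^{10\eta}\big(|D(t)e|+\delta|e|\big)\qquad\text{for all }e\in\R^n.
\end{equation}
Then $\T_c(u)$ is negligible unless $\{u\}\times c\subset\mathcal S$. Indeed, suppose that \eqref{eq:S} fails for some $t_0\in c$ and some unit vector $e$. Put $\theta=R^{5\eta}(|D(t_0)e|+\delta)$. In the variable $(t-t_0)/\delta$, the vector field $e\cdot\nabla_x$ and the function $e\cdot(\xi(t)-\xi(t_0))$ are $O(\theta)$ on $c$, with all their derivatives. So each integration by parts in the direction $e$ gains $R^{-5\eta}$.

\emph{Step 2: a normal vector.} Consider a triangular box inside $\mathcal S$, with coordinates $\sigma=(v,s)$, so that $u=u(v)$ and $t=t(\sigma)$. Then $\gamma(v)=\Gamma(u(v))$ is a bounded polynomial map. Define
$$L(\sigma)e=\big(D(t(\sigma))e,\ d\gamma(v)^Te\big).$$
This is small when $e$ is both a long direction of $X$ and a normal direction of $\gamma$. Let $V_i$ be the span of the coordinate vectors $e_1,\dots,e_i$, and let $m_i(\sigma)$ be the minimum of $|Le|$ over unit vectors $e\in V_i$. Call $\sigma$ \emph{transversal} if $m_n\ge\tau_{nb}$.

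If $\sigma$ is not transversal, let $i$ be least with $m_i<\tau_{ib}$. Let $z(\sigma)$ minimize $|Lz|$ over $e_i+V_{i-1}$. For fixed $i$, this is a rational function of $\sigma$. The matrices $dz$, $\partial_sz$ and $(dt,dz)$ have at most $4n$ nonzero singular values in all. So there is a least $j$ with $(i-1)b\le j<ib$ such that none of them lies in $[\tau_{j+1},\tau_j)$. Put $\kappa=\tau_j$, so that $\tau_{j+1}=\kappa^M\ge\delta$. Let $k$, $k_0$ and $k_1$ be the numbers of singular values of the three matrices, in this order, that are at least $\kappa$.

Partition the cube into the transversal set and the level sets of $(i,j,k,k_0,k_1)$. By Lemmas \ref{lem:box} and \ref{lem:gen}, the generic points of $O(R^{2\eta})$ such boxes cover $\mathcal S$ up to negligible measure. Discard a set of $u$ of negligible measure. We can then assign measurably, to each $(u,c)$ with $\{u\}\times c\subset\mathcal S$, one box and one generic point of it whose image lies in $\{u\}\times c$. It suffices to estimate the sum of the $\T_c(u)$ assigned to one box.

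\emph{Step 3: transversal points.} Here we can afford a factor $\delta^{-C}$. So fix $c$ and a $\delta$-cube $I$ of values of $v$, such that some transversal point $\sigma_0=(v_0,s_0)$ has $v_0\in I$ and $t(\sigma_0)\in c$. After a Fourier expansion of the amplitude, it suffices to bound $\int_I|\hat g(-\gamma(v))|^2dv$, where $|g|\le1$ and $g$ is supported in one of the pieces of $\chi(c\cap Q)$ given by (F4).

Let $x$ and $y$ lie in that piece, and join them in it by an arc of length $O(|x-y|)$. Along the arc, $D$ is within $O(R^\eta\delta)$ of $D(t(\sigma_0))$, and $\int D\dot x=\delta^{-1}\int\dot t=O(1)$. Hence
$$|D(t(\sigma_0))(x-y)|\lesssim1+R^\eta\delta|x-y|.$$
If $|x-y|\ge\delta^{-2}$, transversality now gives $|d\gamma^T(x-y)|\gtrsim\tau_{nb}|x-y|$ on the double of $I$. Then $\int e^{i(x-y)\cdot\gamma(v)}\varphi_I(v)\,dv$ is negligible, where $\varphi_I\ge1_I$ is a bump function. Expanding the square, we get
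$$\int_I|\hat g(-\gamma(v))|^2\,dv\lesssim|X|\min(|X|,\delta^{-2n})\le\delta^{-2n}|X|^{2/p}.$$
The Jacobian of $v\mapsto u$ is $O(\mu(P))=O(K^2)$. So the transversal points contribute $O(\delta^{-C}K|X|^{1/p})$, as required.

\emph{Step 4: a rank inequality.} Consider a generic point that is not transversal, and work on the ball of radius $\kappa/2$ about it. Call a quantity \emph{small} if it is $O(\kappa^{M/2-C})$. By the choice of $i$ and $\kappa$,
\begin{equation}\label{eq:L}
|Le|\ge\kappa|e|\quad\text{for }e\in V_{i-1},\qquad|Lz|\lesssim\kappa^{M-C},
\end{equation}
and $z$ and its first three derivatives are $O(\kappa^{-C})$. Interpolating between $Lz$ and its second derivatives shows that the first derivatives of $Lz$ are small. In particular the exterior derivative of $z\cdot d\gamma$ is small. That is, for unit vectors $w,w'$,
\begin{equation}\label{eq:sym}
dz(w)\cdot d\gamma(w')-dz(w')\cdot d\gamma(w)\quad\text{is small}.
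\end{equation}

Fix a point $\sigma_0$ of the ball, and evaluate all matrices there. If $w\in\ker dt$ is a unit vector and $|e|\le\kappa^{-C}$, then
\begin{equation}\label{eq:fibre}
|e\cdot d\gamma(w)|\lesssim\kappa^{-C}(|De|+\delta)^{1/2}.
\end{equation}
To see this, consider $e\cdot(\gamma-\xi\circ t)$ at $\sigma_0+\theta w$ as a function of $\theta$. By \eqref{eq:S} it is $O(\kappa^{-C}(|De|+\theta^2+\delta))$. Its derivative at $0$ is $e\cdot d\gamma(w)$, and its second derivative is $O(\kappa^{-C})$. Take $\theta=(|De|+\delta)^{1/2}$. If this exceeds $\kappa/2$, there is nothing to prove.

Let $l=\max(k_1-n,0)$. We claim that
\begin{equation}\label{eq:rank}
k\ge k_0+2l,\qquad\text{and}\qquad|D\,dz(w)|\gtrsim\kappa^C|w|\ \text{ on a subspace of dimension }k_0+l.
\end{equation}
Since $\ker dt$ has codimension at most $n$, it contains a subspace $W_1$ of dimension $l$ on which $|dz(w)|\ge\kappa|w|$. The $s$ directions contain a subspace $W_2$ of dimension $k_0$ with the same property. Differentiating the two components of $Lz$, we find that $D\,dz$ is small on $W_1$ and that $d\gamma^Tdz$ is small on $W_2$. Since $dz$ takes values in $V_{i-1}$, \eqref{eq:L} gives
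\begin{equation}\label{eq:W}
|d\gamma^Tdz(w)|\ge\tfrac12\kappa^2|w|\ \text{ on }W_1,\qquad|D\,dz(w)|\ge\tfrac12\kappa^2|w|\ \text{ on }W_2.
\end{equation}
So $W_3=d\gamma^Tdz(W_1)$ is an $l$-dimensional space of $v$ directions.

Let $w=w_2+w_3$ be a unit vector in $W_2\oplus W_3$, and put $e=dz(w)$. Choose $w_1\in W_1$ with $d\gamma^Tdz(w_1)=w_3$, so that $|w_1|\le2\kappa^{-2}|w_3|$. Since $d\gamma(w_2)=0$, we have $|w_3|^2=dz(w_1)\cdot d\gamma(w)$. By \eqref{eq:sym}, \eqref{eq:fibre} and \eqref{eq:W},
$$|w_3|\lesssim\kappa^{-C}\big(|De|^{1/2}+\kappa^{M/2}\big),\qquad|w_2|\lesssim\kappa^{-C}\big(|De|+|w_3|\big).$$
As $|w|=1$ and $M$ is large, $|De|\gtrsim\kappa^C$. This is the second part of \eqref{eq:rank}. On $W_1$, the map $D\,dz$ is small while $dz$ is bounded below. It follows that $|dz(w_1+w)|\gtrsim\kappa^C(|w_1|+|w|)$ for $w_1\in W_1$ and $w\in W_2\oplus W_3$. So $dz$ has at least $k_0+2l$ singular values larger than $\kappa^M$, which is the first part.

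\emph{Step 5: cutting according to $z$.} Near the generic point, choose $k$ components $z'$ of $z$ and some components $\sigma'$ of $\sigma$, so that $(z',\sigma')$ is a coordinate system with bounds $\kappa^{-C}$. We work on a cube in these coordinates whose side is a sufficiently large dimensional power of $\kappa$. The generic points with a given $\kappa$ are covered by $O(\kappa^{-C})$ such cubes, so we fix one of them.

Put $\rho=\kappa^{M/4}$, and divide the range of $z'$ into $O(\rho^{-k})$ cubes $\iota$ of side comparable to $\rho$. Let $\T_\iota(u)$ be the sum of those $\T_c(u)$ whose assigned point has $z'\in\iota$. It comes from a triple with the same $X$ and $a$. By Lemma \ref{lem:rank} applied to $s\mapsto z(v,s)$, and (F2),
\begin{equation}\label{eq:overlap}
\#\{\iota:\T_\iota(u)\ne0\}\lesssim\kappa^{-C}\rho^{-k_0}\qquad\text{for each }u.
\end{equation}

Fix $\iota$. The points with $z'\in\iota$ are within $O(\kappa^{-C}\rho)$ of a leaf on which $z'$ is constant. Let $\sigma_0$ be a point of this leaf. Let $Z\subset V_{i-1}$ be the range of $\partial z/\partial z'$ at $\sigma_0$, and let $Z^+=Z+\R z(\sigma_0)$.

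We first locate the frequencies. By the definition of $k$, we have $\partial z/\partial\sigma'=O(\kappa^{M-C})$. By interpolation, its derivative in $z'$ is small. So $z$ and $\partial z/\partial z'$ vary by a small amount along the leaf. By \eqref{eq:L} and \eqref{eq:sym}, their products with $\partial\gamma/\partial\sigma'$ are small. Hence the projection of $\gamma$ to $Z^+$ varies by a small amount along the leaf. It follows that $\T_\iota$ is supported in $U_{P_\iota}$, where $P_\iota$ is an ellipsoid with semi-axes $\kappa^{-C}\rho$ along $Z^+$ and semi-axes comparable to $1$ in the orthogonal directions. Since $Z^+\ne0$,
\begin{equation}\label{eq:progress}
|P_\iota|\le\rho^{1/2}|P|,\qquad B(P_\iota)\le\rho^{\eps/2}B(P).
\end{equation}

We next locate the spatial support. On the leaf, the $(k_1-k+1)$-st singular value of $dt$ is small, by the definition of $k_1$. By Lemma \ref{lem:rank}, (F2) and $\delta\le\rho$, the integrand of $\T_\iota$ is supported in a tame set $S_\iota\subset X$, namely the image of an $O(\kappa^{-C}\rho)$-neighbourhood of the values of $t$ on the leaf, with
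\begin{equation}\label{eq:mass}
|S_\iota|\lesssim\kappa^{-C}\rho^{\,n-k_1+k}|X|\le\kappa^{-C}\rho^{\,k-l}|X|.
\end{equation}

Finally we bound the density of $S_\iota$. Up to a small error, $dz(\sigma_0)$ takes values in $Z$. So by \eqref{eq:rank} there is a subspace $E\subset Z$ of dimension $k_0+l$ on which $|D(t(\sigma_0))e|\gtrsim\kappa^C|e|$. Since our coordinate cube is small, the same holds for $D$ throughout $S_\iota$. The map $\chi^{-1}$ is injective, has differential $\delta D$, and sends $S_\iota$ into $Q$. By (F2), each translate of $E$ therefore meets $S_\iota$ in measure $O(\kappa^{-C}\delta^{-\dim E})$. The ball of radius $1/\delta$ in the coordinates belonging to $P_\iota$ has semi-axes $\kappa^C/(\rho\delta)$ along $Z^+\supset E$. By Fubini's theorem, the quantity $H$ of Lemma \ref{lem:reduce}, for $P_\iota$ and $S_\iota$, satisfies
\begin{equation}\label{eq:density}
H\lesssim\kappa^{-C}\rho^{\,k_0+l}.
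\end{equation}

\emph{Step 6: summation.} By Lemma \ref{lem:reduce}, the induction hypothesis, \eqref{eq:mass} and \eqref{eq:density},
$$\|\T_\iota\|_2\lesssim\kappa^{-C}\rho^{(k-l)/p+(k_0+l)/p'}B(P_\iota)K|X|^{1/p}.$$
We have $1/p\ge1/p'$, and $k-l\ge k_0+l$ by \eqref{eq:rank}. So the exponent of $\rho$ is at least $(k+k_0)/2$. By \eqref{eq:overlap}, the Cauchy--Schwarz inequality and \eqref{eq:progress},
$$\Big\|\sum_\iota\T_\iota\Big\|_2\lesssim\kappa^{-C}\rho^{-(k+k_0)/2}\max_\iota\|\T_\iota\|_2\lesssim\kappa^{-C}\rho^{\eps/2}B(P)K|X|^{1/p}.$$
Summing over the coordinate cubes and the boxes costs another factor $\kappa^{-C}$. Since $\rho^{\eps/2}=\kappa^{M\eps/8}$, the choice of $M$ absorbs all these factors. This proves \eqref{eq:claim2}, and with it Lemma \ref{lem:chirp}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We first show that Knapp examples determine the norm at every scale, for every exponent.

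\begin{thm}\label{thm:local}
Let $\mu$ be as in Theorem \ref{thm:main}, and let $1<p<2$. Put
$$K(R)=\sup_P\mu(P)^{1/2}|P|^{-1/p'},$$
where $P$ ranges over the ellipsoids with all semi-axes at least $1/R$. Then the best constant in \eqref{eq:res}, for $q=2$ and $f$ supported in a ball of radius $R\ge1$, lies between $cK(R)$ and $C_\eps R^\eps K(R)$ for every $\eps>0$.
\end{thm}

\begin{proof}
The lower bound is Knapp's example. For the upper bound we estimate the adjoint operator from $L^2$ to $L^{p'}(B(0,R))$.

Consider first $\mu=\Gamma_*(1_U\,du)$, with $\Gamma$ a bounded polynomial map and $U$ tame. Let $K\ge K(R)$ with $K\ge R^{-O(1)}$. Define
$$\tilde\Gamma(u,u')=\Gamma(u)+u'/R\qquad\text{on}\qquad\tilde U=U\times[-1,1]^n.$$
On functions of $u$ alone, the extension operators of $\Gamma$ and $\tilde\Gamma$ differ by a factor that is comparable to $1$ on $B(0,R)$. So it suffices to treat $\tilde\Gamma$. Its measure $\tilde\mu$ has density $O(R^n)$. For any ellipsoid $P$, let $P^+$ be its $1/R$-neighbourhood. Then
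$$\tilde\mu(P)\lesssim K^2|P^+|^{2/p'}\frac{|P|}{|P^+|}\le K^2|P|^{2/p'}.$$
Thus Lemma \ref{lem:chirp} applies to $\tilde\mu$.

By Lemma \ref{lem:box}, there are $O(R^\eps)$ boxes $\chi$ in $\tilde U$ such that the sets $\chi(\frac14Q)$ cover $\tilde U$ up to negligible measure. Fix one, with Jacobian $J$, and put $\Psi(x,v)=4Rx\cdot\tilde\Gamma(\chi(v))$. By the Cauchy--Schwarz inequality in $v$ and Lemma \ref{lem:chirp}, \eqref{eq:test} holds with $p_1=p$, $p_2=2$ and $B=R^\eps KJ^{-1/2}R^{-n/p'}$. Apply Lemma \ref{lem:test} and undo the changes of variables. The extension operator restricted to $\chi(\frac14Q)$ then has norm $O(R^{2\eps}K)$. Summing over the boxes settles the polynomial case.

In the smooth case we use Taylor approximation and, as in \cite{CFW}, a dyadic decomposition of the weight. Divide $Q$ into cubes of side comparable to $R^{-\eps}$. On each of them, replace $\Gamma$ and $h$ by Taylor polynomials $\Gamma_1$ and $h_1$, with error $O(R^{-2A})$. If $A$ is large, then the change in the operator and the contribution of the set $\{|h_1|\le R^{-A}\}$ both have norm $O(1)=O(K(R))$. The rest of the cube is a union of $O(\log R)$ tame sets $U$, on each of which $w$ is comparable to a constant $w_U$. The polynomial case applies to $\Gamma_1$ and $U$ with $K$ comparable to $w_U^{-1/2}K(R)$. Adding up the pieces gives the bound $O(R^{C\eps}K(R))$.
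\end{proof}

We now prove Theorem \ref{thm:main}. Only the positive statement remains. By interpolation with the trivial bound from $L^1$ to $L^\infty$, we may take $q=2$. Choose $p_0$ with $2/p'<2/p_0'<\alpha(\mu)$, so that $p<p_0<2$. For the exponent $p_0$ we have $K(R)=O(1)$.

We need some decay of the kernel $k(x)=\int e^{ix\cdot\Gamma}w\,du$. Let $|x|$ be comparable to $R$, and divide $Q$ into cubes of side comparable to $R^{-\eps_1}$, where $0<d\eps_1<1/p_0'$. On each cube replace $w$, which is H\"older continuous, by a constant. Replace $x\cdot\Gamma$ by a Taylor polynomial, with error $O(1/R)$. If this polynomial has oscillation at least $R^{1/2}$, then van der Corput's lemma for polynomials \cite[Proposition 2.1]{SW} bounds the average of the integrand by a negative power of $R$. Otherwise $\Gamma$ maps the cube into a slab of width $O(R^{-1/2})$, and the integral of $w$ over the cube is $O(R^{-1/p_0'})$. Hence $|k(x)|\lesssim R^{-\eps_2}$ for some $\eps_2>0$.

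Decompose $k$ smoothly into dyadic pieces $k_R$, supported where $1+|x|$ is comparable to $R$. Each cutoff is a superposition of characters of bounded total mass, and multiplying $k$ by a character amounts to modulating the test functions. By Theorem \ref{thm:local} and the Cauchy--Schwarz inequality,
$$|\langle k_R*f,g\rangle|\lesssim R^{2\eps}\|f\|_{p_0}\|g\|_{p_0}$$
when $f$ and $g$ are supported in balls of radius $R$. Because of the support of $k_R$, and since $p_0\le2$, this extends to all $f$ and $g$. Interpolate with $\|k_R\|_\infty\lesssim R^{-\eps_2}$, and take $\eps$ small. The norms of the $k_R$ from $L^p$ to $L^{p'}$ are then summable. Since $\int|\hat f|^2d\mu=\langle k*f,f\rangle$, Theorem \ref{thm:main} follows.

\section{Proof of Proposition \ref{pro:affine}}\label{sec:affine}

We may assume that $w\not\equiv0$. By Theorem \ref{thm:main} it suffices to show that $\alpha(\mu)\ge\frac{n-1}{n+1}$.

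For the graph of a polynomial of degree $O(1)$, the affine surface measure of the part inside an ellipsoid $P$ is $O(|P|^{\frac{n-1}{n+1}})$. This is well known (see \cite{Gr}), and we recall the reason. By affine covariance we may take $P$ to be the unit ball. There the area and the total absolute Gaussian curvature are both $O(1)$, by B\'ezout's theorem, and H\"older's inequality finishes the argument.

Now let $\phi$ be smooth. We may assume that $P$ has diameter $O(1)$ and that $R=1/|P|$ is large. Then the semi-axes of $P$ are $\gtrsim1/R$. On cubes of side comparable to $R^{-\eps}$, replace $\phi$ by Taylor polynomials with $C^2$ error $O(R^{-n-1})$. This changes $w$ by $O(1/R)$, and points of the graph in $P$ stay in the double of $P$. Summing over the cubes gives $\mu(P)\lesssim R^{(n-1)\eps}|P|^{\frac{n-1}{n+1}}$. Since $\eps$ is arbitrary, the proposition follows.

\section{Appendix}\label{sec:app}

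Here we prove the four lemmas stated in Section \ref{sec:tools}. Since $\eta$ is arbitrary, a count of $R^{O(\eta)}$ boxes suffices in Lemma \ref{lem:box}.

\begin{proof}[Proof of Lemma \ref{lem:box}]
We induct on the dimension, the case of dimension $0$ being trivial. Write points as $(x',x)$ with $x\in[-1,1]$, and fix a large integer $m$. There are $O(1)$ tame functions $-1=b_0(x')\le\dots\le b_J(x')=1$ with the following property. Between consecutive ones, each given function $g(x',\cdot)$ is $C^{m+1}$, and its derivatives up to that order do not change sign. Repeated use of the mean value theorem gives
\begin{equation}\label{eq:dist}
|\partial_x^jg(x',x)|\lesssim\|g\|_\infty\big(\min_i|x-b_i(x')|\big)^{-j},\qquad j\le m.
\end{equation}

Let $d_k=\exp(kR^{-\eta})$ and $\ell_k=20R^{-\eta}d_k$ for $k\in\mathbb Z$. Take a partition of unity on $(0,\infty)$ by $\ell_k$-smooth functions $\psi_k$ supported within $\ell_k/8$ of $d_k$. The indicator function of $(b_i,b_{i+1})$ is
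$$\sum_{k,l}\psi_k(x-b_i)\,\psi_l(b_{i+1}-x).$$
With an error that is negligible in $L^1$, we may keep only the $O(R^{3\eta})$ terms with $R^{-A}\le d_k,d_l\le3$.

Consider one term, and assume by symmetry that $d_k\le d_l$. It vanishes unless $x'$ lies in the tame set
$$E=\{x':|b_{i+1}-b_i-d_k-d_l|\le\ell_l\}.$$
For $x'\in E$ substitute $x=b_i(x')+d_k+\ell_kt$. For $|t|\le2$ this point is at distance $\gtrsim d_k$ from both ends of the interval. By \eqref{eq:dist}, each $g$ agrees with its Taylor polynomial in $t$ up to $O(\|g\|_\infty R^{-\eta m})$, which is negligible for large $m$.

Apply the induction hypothesis, with a larger $A$, to $1_E$, $b_i$, $b_{i+1}$ and the Taylor coefficients. Keep the boxes that lie in $E$, and on each of them replace these functions by the approximating polynomials. All errors are negligible, and the substitution becomes a triangular box. On this box $(b_{i+1}-b_i-d_k-d_l)/\ell_l$ becomes a bounded polynomial. So the term, multiplied by the cutoff in $x'$, is $1$-smooth and supported in $\frac14Q$.
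\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gen}]
The points that are not generic lie within $R^{-\eta}$ of a tame set of lower dimension. By (F2), they form a tame set of measure $O(R^{-\eta})$. By Lemma \ref{lem:box}, this set contains $O(R^{\eta'})$ triangular boxes that cover it up to negligible measure. Repeat the construction in each of them. After $J$ rounds, what is left has relative measure $O(R^{J(\eta'-\eta)})$, plus a negligible amount. First choose $J$ large, and then $\eta'=\eta/(2J)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stat}]
Start with any decomposition given by Lemma \ref{lem:box}, and work in the coordinates of one box. Let $L_1=\sup_Q|\nabla_t\phi|$. If $L_1\le R^\eta L$, keep the box. Otherwise insert the cutoff $\varphi(R^{\eta/4}\nabla_t\phi/L_1)$, where $\varphi$ equals $1$ on the unit ball and is supported in its double. The complementary part is negligible, since each integration by parts in $t$ gains
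$$R^{\eta/4}\max(L,R^{\eta/4})/L_1\le R^{-\eta/2}.$$
Decompose the set $\{|\nabla_t\phi|\le2R^{-\eta/4}L_1\}$ by Lemma \ref{lem:box}, with exponent $\eta'$. On each new box the argument of the cutoff is a bounded polynomial, so the cutoff is $1$-smooth. Since the box is triangular and lies in $Q$, the new value of $L_1$ is $O(R^{-\eta/4}L_1)$. The process stops after a number of rounds that does not depend on $\eta'$, and we take $\eta'$ small accordingly.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rank}]
At each point, $dF$ is within $\theta$ of a matrix of rank at most $k$. Choose rows of that matrix spanning a maximal volume. This gives a set $I$ of at most $k$ components such that $|dF(w)|\lesssim|dF_I(w)|+\theta|w|$ for all $w$. Partition the domain tamely according to $I$. In each part, select one point from each component of each fibre of $F_I$. The selected set is tame and has dimension at most $k$. Every point is joined to a selected point by a tame arc in its part along which $F_I$ is constant, and along this arc $F$ varies by $O(\theta)$.
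\end{proof}

\end{document}
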